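\documentclass[12pt,journal,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\allowdisplaybreaks

\begin{document}
\title{No Algorithm Approximates the Capacity of Fast Fading Interference Channels with No CSIT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The capacity region of the two-user fast fading interference channel (FF-IC) with no channel state information at the transmitters (CSIT) is known to within a constant gap when the fading has a finite logarithmic Jensen's gap. We show that this result cannot be extended to many users with general fading. Consider 100 single-antenna users and independent memoryless links, each with Rayleigh fading and finite-state shadowing. From any Turing machine we construct such a channel and a tuple of generalized degrees of freedom that is achievable if and only if the machine halts. Hence no algorithm finds the capacity region to within a constant gap, and every outer bound that an algorithm can evaluate is loose by a fixed fraction of $\log \mathrm{SNR}$ on some channel. The main step is a rigidity result: any code that attains the prescribed rates must, in an entropic sense, repeat whole symbols along permutations of the time slots. The undecidability theorem behind the refutation of the Aldous--Lyons conjecture then applies to these permutations.
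\end{abstract}

\section{Introduction}

Exact capacity regions of interference channels (ICs) are rarely available. Since \cite{ETW}, the accepted substitute has been an explicit region that lies within a constant number of bits of capacity for all link strengths. Sebastian, Karakus and Diggavi \cite{SKD} found such a region for the two-user FF-IC with no CSIT, for fading with a finite logarithmic Jensen's gap. They closed by raising two extensions: general fading distributions, beginning with bursty links, and more than two users. In this paper we prove that the two extensions cannot be made together. With 100 users, even the leading term of the capacity region at high SNR is not computable.

\subsection{Related work}

For two static users, Han--Kobayashi rate-splitting \cite{HK} is within one bit of capacity \cite{ETW}. The same gap holds under fading if each transmitter knows the strength of the interference it causes \cite{Farsani}. With no CSIT and arbitrary fading, constant gaps are known for the broadcast channel \cite{TY} and the one-sided IC \cite{ZG}. The binary fading IC is studied in \cite{VMAZ}.

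For more users, constant-gap results cover special networks, such as the many-to-one IC \cite{BPT} and, outside an outage set of gains, the symmetric IC \cite{OEN}. One known obstacle is that the degrees of freedom of static channels depend on the arithmetic of the gains \cite{EO}. Channel uncertainty removes this obstacle. Davoodi and Jafar introduced aligned image sets \cite{DJ1} and used them to find the generalized degrees of freedom (GDoF) of the symmetric $K$-user IC under finite precision CSIT \cite{DJ2}, and to bound partially connected networks with fast fading \cite{DJ3}. One could therefore hope for a general solution when every link has Rayleigh fading. Jafar's connection between interference management and index coding \cite{Jafar} is an earlier sign that the general problem is hard.

Capacity is known to be uncomputable for channels with memory \cite{EP,BSP}. Li \cite{Li} proved that solvability of network coding is undecidable, and K\"uhne and Yashfe \cite{KY} did the same for entropic representability of matroids. Both encode groups into entropy constraints, as we do. Their theorems concern exact solutions and instances of unbounded size, so they do not exclude approximation. Related questions for quantum channels are studied in \cite{BMZ}. Our source of undecidability is the theorem of Bowen, Chapman, Lubotzky and Vidick on subgroup tests \cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}.

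\subsection{Contribution and outline}

Our main result is Theorem~\ref{thm:main}. The network in it has a fixed size and single antennas. Its links are memoryless and independent, and each has a Rayleigh factor, so there are no exact relations between gains. The Turing machine affects the channel only through the shadowing distributions. The error that no algorithm can avoid is of order $\log\mathrm{SNR}$.

The theorem of \cite{BCLV,BCV} is about permutations, while a code is an arbitrary set of complex vectors. Most of our work goes into closing this gap. We design receivers whose rate requirements force eight transmitters to send each symbol in exactly two time slots. This gives eight perfect matchings of the slots. Other receivers then measure the local structure of the graph that these matchings form.

Section~\ref{sec:model} gives the model. Section~\ref{sec:cut} expresses received entropy as a minimum cut. Section~\ref{sec:graph} states an undecidable problem on matchings. Section~\ref{sec:main} states and proves the main result. Two proofs are deferred to the appendices.

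\section{Model and Notation}\label{sec:model}

The $K$-user FF-IC is
\begin{equation}
Y_k(t)=\sum_{j=1}^K g_{jk}(t)X_j(t)+Z_k(t),\qquad g_{jk}(t)=P^{\alpha_{jk}(t)/2}\gamma_{jk}(t).
\end{equation}
The noises $Z_k(t)$ and the Rayleigh factors $\gamma_{jk}(t)$ are $\mathcal{CN}(0,1)$. Each \emph{exponent} $\alpha_{jk}(t)$ models shadowing and takes finitely many nonnegative rational values with rational probabilities. All these variables are independent, and their distributions do not depend on the slot $t$. A \emph{fading model} is the list of the $K^2$ exponent distributions. Receiver $k$ knows its incoming exponents and gains, and wants the message of transmitter $k$. The transmitters know only the distributions, and every codeword has average power at most one.

We use the \emph{admissible} values $P=4^r$, where $r$ is a positive multiple of the denominators of all exponents. The capacity region is $\mathcal C(P)$. Logarithms have base 2, and $(\cdot)^+$ acts on each coordinate. Floors of complex numbers act on the real and imaginary parts.

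\emph{Asymptotic notation.} We consider independent inputs $X_1,\dots,X_K\in\mathbb C^n$ of average power at most one, along a sequence $P\to\infty$ on which $n$ may vary. We put
\[
\HH(\cdot)=\frac{H(\cdot)}{n\log P},\qquad \nm{x}=\frac1n\sum_{t=1}^n\E|x_t|.
\]
We write $a\lesssim b$ for $a\le b+o(1)$, and $a\approx b$ for $a=b+o(1)$. A variable is \emph{determined} by another if its conditional entropy $\HH$ is $o(1)$.

\emph{Depth vectors.} Let the integer $\Lambda$ bound all exponents. A \emph{depth vector} $x$ has $n$ entries in $\frac1r\mathbb Z\cap[0,\Lambda]$. We write $X[x]$ for the list of the $\fl{P^{x_t/2}X(t)}$ over the slots with $x_t>0$. A number stands for a constant vector, and for a set $D$ of slots $X[D]$ means $X[1_D]$.

Depth vectors and sets may be random and may depend on the inputs. Entropies are conditioned on the exponents and on all depth vectors and sets that appear in the same argument. There are boundedly many of these, and each has entropy at most $n\log(\Lambda r+1)$. Adding or removing such conditioning therefore changes $\HH$ by $o(1)$. All $o(1)$ terms are uniform in the choice of these vectors and sets.

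The quantizers are nested, so $X[x\vee y]$ is equivalent to the pair $(X[x],X[y])$, where $\vee$ is the coordinatewise maximum. Counting digits and using the power constraint gives
\begin{equation}\label{eq:lip}
\HH(X[x]\mid X[y])\lesssim\nm{(x-y)^+}.
\end{equation}
By the chain rule, equality passes to intermediate depths:
\begin{equation}\label{eq:full}
h\le y\le x,\quad \HH(X[x]\mid X[h])\gtrsim\nm{x-h}\quad\Longrightarrow\quad \HH(X[y]\mid X[h])\approx\nm{y-h}.
\end{equation}

\section{A minimum-cut characterization of received entropy}\label{sec:cut}

Let $S(t)=\sum_jP^{\alpha_j(t)/2}\gamma_j(t)X_j(t)$ be a sum of some of the terms at one receiver. We abbreviate $\HH(\fl S\mid\gamma)$ to $\HH(S)$. A \emph{cut} is a depth vector $u$ that is a function of the exponents and the inputs. Its cost is
\[
\mathrm{cost}(u)=\nm u+\sum_j\HH\big(X_j[(\alpha_j-u)^+]\big).
\]
Thus a cut pays in full for the levels below $u$, and pays separately for each input above $u$.

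\begin{lem}\label{lem:cut}
We have $\HH(S)\approx\inf_u\mathrm{cost}(u)$. If $S$ is the whole signal at receiver $k$, and $S^-$ omits the term of $X_k$, then
\begin{equation}\label{eq:rate}
\frac{I(X_k;Y_k\mid\alpha,\gamma)}{n\log P}\approx\HH(S)-\HH(S^-).
\end{equation}
The errors are $O(\log(\Lambda r)/r)$, with constants that depend only on $K$.
\end{lem}
\begin{IEEEproof}
See Appendix~\ref{app:cut}. The lower bound is a collision estimate of the kind used for aligned images \cite{DJ1} and in Kaufman's proof of the projection theorem \cite{Kaufman}.
\end{IEEEproof}

\subsection{Markers}

\begin{defn}
Let $h$ be a deterministic depth vector. An input $M$ is \emph{silent above $h$} if $\HH(M[h])\approx0$. It is a \emph{marker of depth $h$} if, in addition, $\HH(M[\Lambda])\approx\nm{\Lambda-h}$.
\end{defn}

Independent noise of power $P^{-h_t}$ in slot $t$ is the basic example. By \eqref{eq:lip} and \eqref{eq:full}, a marker has $\HH(M[x])\approx\nm{(x-h)^+}$ for every $x$. An input that is only silent above $h$ satisfies this with $\lesssim$. Both properties survive a change of $h$ by $o(1)$ in norm.

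\begin{lem}\label{lem:jam}
Suppose some inputs in $S$ are markers, with depths $h^i$ and exponents $\alpha_i$. Define their \emph{level} by $w=\max_i(\alpha_i-h^i)^+$. Then in Lemma~\ref{lem:cut} we may restrict to $u\ge w$ and omit the markers from the cost. In particular, if $S$ has at most one other input $X$, with exponent $\alpha$, then
\begin{equation}\label{eq:jam}
\HH(S)\approx\nm w+\HH\big(X[(\alpha-w)^+]\big).
\end{equation}
If the inputs are only silent above the $h^i$, then \eqref{eq:jam} holds with $\lesssim$.
\end{lem}
\begin{IEEEproof}
The marker terms vanish when $u\ge w$, and this needs only silence. Replacing $u$ by $u\vee w$ adds $\nm{(w-u)^+}$ to $\nm u$. It removes marker terms whose sum is at least as large, and it increases no other term. For \eqref{eq:jam}, the cut $u=w$ is optimal by \eqref{eq:lip}.
\end{IEEEproof}

The next lemma turns a cut that depends on the inputs into one that does not.

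\begin{lem}\label{lem:rigid}
Let $X,X'$ be two of the inputs. Let $x,b$ be depth vectors with disjoint supports, independent of the inputs. Put $F(z)=\HH(X[z]\mid X[b])$, and define $F'$ likewise from $X'$. Let $y\le x$ be a function of $x$, $b$, the inputs and further independent randomness. Suppose that
\[
F(x)\gtrsim\rho,\qquad F'(x)\gtrsim\rho,\qquad \nm{x-y}+F(y)+F'(y)\lesssim\rho.
\]
Then some $\bar y\le x$ that is a function of $(x,b)$ alone has $\nm{y-\bar y}\approx0$, $\nm{x-\bar y}\approx\rho$ and $F(\bar y)\approx0$.
\end{lem}
\begin{IEEEproof}
By \eqref{eq:lip}, every $z\le x$ has $\nm{x-z}+F(z)\gtrsim\rho$, and the same holds for $F'$. Hence $F(y)\approx F'(y)\approx0$ and $\nm{x-y}\approx\rho$.

Suppose $z$ and $z'$ both satisfy $F\approx0$ and $\nm{x-\cdot}\approx\rho$. Then $F(z\vee z')\approx0$, so $\nm{x-(z\vee z')}\gtrsim\rho$, and
\[
\nm{z-z'}=\nm{x-z}+\nm{x-z'}-2\nm{x-(z\vee z')}\approx0.
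\]
The same argument applies to $F'$.

Given $(x,b)$, write $y=y(X,\Xi)$, where $\Xi$ is independent of $X$ and includes $X'$. Let $\tilde X,\tilde\Xi$ be conditionally independent copies. The vectors $y(X,\Xi)$ and $y(X,\tilde\Xi)$ share $X$, so they are within $o(1)$ in norm. The vectors $y(X,\tilde\Xi)$ and $y(\tilde X,\tilde\Xi)$ share the copy of $X'$, so they are also within $o(1)$. For each $(x,b)$, fix the best value of $(\tilde X,\tilde\Xi)$, and let $\bar y=y(\tilde X,\tilde\Xi)$. The remaining assertions follow from \eqref{eq:lip}.
\end{IEEEproof}

\subsection{Codes that follow a matching}

Let $\phi$ be a perfect matching of the slots, viewed also as an involution. Let $e_\phi(D)$ be the number of its pairs that meet $D$.

\begin{defn}
An input $X$ is a \emph{$\phi$-code} if $\HH(X[D])\approx\E e_\phi(D)/n$ for every random set $D$.
\end{defn}

The \emph{exact} $\phi$-code draws one symbol for each pair and sends it in both slots. The symbols are independent and uniform on the $P$ points $(k+\mathrm il)/(2\sqrt P)$ with integers $0\le k,l<\sqrt P$. It is a $\phi$-code.

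\begin{lem}\label{lem:graph}
Let $a\ge1$, and let $S$ consist of $\phi_j$-codes $X_j$, $j\in J$, and markers. Suppose $X_j$ has exponent $a$ on a random set $O_j$ and exponent $0$ elsewhere. Suppose the level of the markers is $0$ on a random set $N$ and $a$ elsewhere. With $e(C)=\sum_je_{\phi_j}(C\cap O_j)$,
\[
\HH(S)\gtrsim a-\frac1n\E\max_{C\subseteq N}\big(a|C|-e(C)\big).
\]
For exact codes this holds with $\approx$.
\end{lem}
\begin{IEEEproof}
By Lemma~\ref{lem:jam}, it suffices to consider cuts $u\le a$ that equal $a$ outside $N$. Put $y=\min(a-u,1)$, so that $u\ge a(1-y)$. Let $D_j$ contain, from each pair of $\phi_j$, a slot where $y1_{O_j}$ is largest. Then $\HH(X_j[D_j])\approx\nm{1_{D_j}}$. By \eqref{eq:full}, the term of $X_j$ in the cost is $\gtrsim\nm{y1_{O_j\cap D_j}}$.

Now $y$ is the average over $\vartheta\in(0,1)$ of the indicators of the sets $C_\vartheta=\{t:y_t>\vartheta\}\subseteq N$. So the cost is $\gtrsim$ the average of $\E[a(n-|C_\vartheta|)+e(C_\vartheta)]/n$. For exact codes, the cut that is $0$ on the best $C$ and $a$ elsewhere gives the reverse bound.
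\end{IEEEproof}

\section{An undecidable problem on matchings}\label{sec:graph}

A \emph{base graph} $\Theta$ has vertex set $V=\{1,\dots,\nu\}$, with $\nu\ge4$, and eight perfect matchings $\theta_1,\dots,\theta_8$. We call $j$ the \emph{color} of $\theta_j$, and require that colors $1,\dots,7$ connect $V$. A \emph{$\Theta$-graph} consists of perfect matchings $\phi_1,\dots,\phi_8$ of $n$ slots and a label $h_t\in V$ for each slot.

For a set $J$ of colors, a \emph{$J$-orbit} is a connected component of the edges with those colors. A $J$-orbit of a $\Theta$-graph is \emph{faithful} if the labels map it isomorphically, preserving colors, onto a $J$-orbit of $\Theta$. Put
\[
J_1=\{1,\dots,7\},\quad J_2=\{3,8\},\quad J_3=\{4,8\},\quad J_4=\{5,8\},\quad J_5=\{1,6,8\}.
\]
Let $k_i(v)$ be the size of the $J_i$-orbit of $v$ in $\Theta$, and let $k_0=\min_vk_5(v)$.

\begin{defn}
A $\Theta$-graph is an \emph{$\eta$-solution} if:
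\begin{enumerate}
\item[(S1)] all but $\eta n$ slots satisfy $h_{\phi_j(t)}=\theta_j(h_t)$ for every $j$;
\item[(S2)] for each $i\le4$, all but $\eta n$ slots lie in faithful $J_i$-orbits;
\item[(S3)] at least $(k_0/\nu-\eta)n$ slots lie in faithful $J_5$-orbits of size $k_0$;
\item[(S4)] at most $\eta n$ slots have $\phi_7(t)=\phi_8(t)$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:graph}
An algorithm maps each Turing machine $\TM$ to a base graph $\Theta$ and a rational $\eta>0$ with the following properties. If $\TM$ halts, there is a $0$-solution whose slots split into two halves $T_A,T_B$, with every edge joining the two halves. If $\TM$ does not halt, there is no $\eta$-solution.
\end{prop}
\begin{IEEEproof}
The theorem of \cite{BCLV,BCV} uses an unbounded number of permutations. Appendix~\ref{app:graph} states it and packs its instances into eight matchings.
\end{IEEEproof}

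\section{The approximate capacity region is not computable}\label{sec:main}

\begin{thm}\label{thm:main}
Fix $K\ge100$. An algorithm maps each Turing machine $\TM$ to a $K$-user fading model, a rational tuple $\mathbf d\ge0$ and an integer $c$ such that:
\begin{enumerate}
\item[(a)] If $\TM$ halts, then $\mathbf R(P):=(\mathbf d\log P-c\lceil\log\log P\rceil\mathbf 1)^+$ lies in $\mathcal C(P)$ for every admissible $P$.
\item[(b)] If $\TM$ does not halt, then for some $\delta>0$ we have $(\mathbf d-\delta\mathbf 1)^+\log P\notin\mathcal C(P)$ for all large admissible $P$.
\end{enumerate}
In particular, $\mathbf d$ is an achievable GDoF tuple if and only if $\TM$ halts.
\end{thm}
\begin{IEEEproof}
See subsections \ref{sec:channel} to \ref{sec:converse}.
\end{IEEEproof}

An \emph{effective outer bound} is an algorithm that takes a fading model, an admissible $P$ and a rational rate tuple, always halts, and accepts every tuple in $\mathcal C(P)$. Its \emph{gap} is the least $\Delta$ such that $(\mathbf R-\Delta\mathbf 1)^+\in\mathcal C(P)$ for every accepted $\mathbf R$.

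\begin{cor}\label{cor:outer}
Fix $K\ge100$. For every effective outer bound there are a fading model and a $\delta>0$ such that its gap exceeds $\delta\log P$ for all large admissible $P$. Hence no algorithm determines the capacity region to within a constant gap, or to within any computable gap that is $o(\log P)$ for each model.
\end{cor}
\begin{IEEEproof}
Given $\TM$, run the outer bound on $\mathbf R(P)$ for all admissible $P$ in turn. By (a), a rejection proves that $\TM$ does not halt. The non-halting machines cannot be enumerated, so some non-halting $\TM$ is never rejected. By (b), the gap for its model is at least $\delta\log P-c\lceil\log\log P\rceil$ for large $P$. Decreasing $\delta$ gives the first assertion.

For the second, enlarge the approximate region by its gap, and by one more bit to absorb numerical error. This gives an effective outer bound with gap $o(\log P)$.
\end{IEEEproof}

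\begin{rem}
Let $\TM$ search for a contradiction in ZFC. If ZFC is consistent, we obtain a specific 100-user channel and a GDoF tuple that is not achievable, although ZFC cannot prove this. Such a proof, combined with (a), would establish the consistency of ZFC.
\end{rem}

\subsection{Discussion}

The regions in \cite{ETW,SKD,TY,ZG} are given by inequalities that can be evaluated numerically. Corollary~\ref{cor:outer} excludes every answer of this kind, however many inequalities or auxiliary variables it uses. It allows the constant gap to depend on $K$, and even on the fading model if that dependence is computable.

A link whose exponent takes two different values has a logarithmic Jensen's gap that grows like $\log P$. Over all $P$ its gap is therefore infinite, as for bursty links. Our channels use such links, so the theorem does not cover plain Rayleigh fading.

Random shadowing matters because it treats each slot separately. A codeword symbol holds about $\log P$ bits, and a code could scatter these bits over many slots. Test (T5) below reveals a random set of slots. It then charges for every other slot whose symbol is not entirely predictable. Only codes that keep each symbol in one piece can pass it.

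\subsection{The channel}\label{sec:channel}

Take $\Theta$ and $\eta$ from Proposition~\ref{prop:graph}, and put $\Lambda=\nu+1$. Choose a positive rational $p\le\min(\eta/3,1/98)$ and an integer $m$ with $2^{-m}\le p^{\nu+1}$. Put $\epsilon=1/(2m)$. For a function $F$ on $V$, write $\av F=\nu^{-1}\sum_vF(v)$.

We need some auxiliary functions. For each color $j$, choose an injective rational $f_j$ on $V$ with
\[
f_j\circ\theta_j=-f_j,\qquad |f_j|\le1/(2\Lambda).
\]
Let $q_0(v)=1-v/\Lambda$. The functions $q_0$ and $q_0\pm f_j$ are nonincreasing, with values in $[0,1]$. For each such function $q$, let $\alpha_q\in\{1,\dots,\Lambda\}$ be random with $\Pr(\alpha_q>v)=q(v)$ for $v\in V$. Put
\[
\bar\Phi_j(q)=\av{\E(\alpha_q-\cdot)^+}-\tfrac12\av{q\cdot(q\circ\theta_j)}.
\]
On $[0,\Lambda]$, let $\Psi_1$ be the distance to $V$. Let $\Psi_2$ equal $\sum_jf_j^2$ on $V$, interpolated linearly and constant outside $[1,\nu]$. Both are piecewise linear with breaks at multiples of $1/2$, so each is a constant plus a rational combination of functions $(a-z)^+$. Separating positive and negative coefficients gives
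\begin{equation}\label{eq:psi}
\Psi_i(z)=c_i'+c_i\big(\E(\beta_i-z)^+-\E(\beta_i'-z)^+\big),\qquad c_i>0,
\end{equation}
for random variables $\beta_i,\beta_i'\in\frac12\mathbb Z\cap[0,\Lambda]$.

There are three kinds of users. A user's \emph{target} is its entry of $\mathbf d$. Every link not mentioned has exponent $0$.
\begin{itemize}
\item There are 22 \emph{senders}. The six senders $M,M',A,A',B,B'$ have direct exponent $\Lambda$ and target $\Lambda/2$. The sixteen senders $X_j,X_j'$, $1\le j\le8$, have direct exponent $1$ and target $1/2$.
\item A \emph{follower} belongs to one of $M,A,B$. Its transmitter is heard only by its own receiver and in (T1).
\item A \emph{tester with bound $\beta$} has direct exponent $\Lambda$ and target $\Lambda-\beta$. Its transmitter is heard only by its own receiver.
\end{itemize}
The followers and testers are as follows.
\begin{enumerate}
\item[(T1)] A tester with bound $\Lambda/2$ hears $M$, $M'$ and all followers of $M$ at exponent $\Lambda$. There are two more such testers, for $A$ and for $B$.
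\item[(T2)] A follower of $A$ has direct exponent $\Lambda$ and target $\Lambda/2$. It hears $B$ at exponent $\Lambda$.
\item[(T3)] For $i=1,2$, a tester with bound $\av{\E(\beta_i-\cdot)^+}$ hears $M$ at exponent $\beta_i$. A follower of $M$ has direct exponent $\beta_i'$ and target $\av{\E(\beta_i'-\cdot)^+}$.
\item[(T4)] Each of the sixteen senders $X_j,X_j'$ is heard at exponent $1$ by its own follower of $A$ and its own follower of $B$. These followers have direct exponent $1$ and target $1/2$.
\item[(T5)] For each $j$, a tester with bound $7/4$ hears $X_j$ and $X_j'$ at exponent $2$, $B$ at exponent $1$, and $A$ at exponent $0$ or $2$ with equal probability.
\item[(T6)] For each $j$, three users hear $X_j$ at exponent $1$. One is a tester with bound $1/2+\bar\Phi_j(q_0)$, which also hears $M$ at exponent $\alpha_{q_0}$. The other two are followers of $M$ with direct exponent $\alpha_q$ and target $\bar\Phi_j(q)$, for $q=q_0\pm f_j$.
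\item[(T7)] For $i=1,\dots,5$, put $a_i=|J_i|/2+\epsilon$. A tester with bound $a_i-\epsilon\omega_i$ hears each $X_j$, $j\in J_i$, at exponent $a_i$. It hears each of $A,B$ at exponent $0$ with probability $p$, and at exponent $a_i$ otherwise. Here $\omega_i=\av{p^{k_i}}$ for $i\le4$, and $\omega_5=p^{k_0}k_0/\nu$.
\item[(T8)] A tester hears each of $X_7,X_8$ at exponent $1$ with probability $p$, and at exponent $0$ otherwise. Its bound is $\beta_*=1-(1-p)^2(1+p^2+p^4)$.
\end{enumerate}
The number of users is $22+3+1+4+32+8+24+5+1=100$. For $K>100$ we add users with target $0$. All exponents are at most $\Lambda$.

\subsection{Evaluation of the last three tests}

The next claim serves both directions of the proof. Consider a $\Theta$-graph and a partition of its slots into halves $T_A,T_B$. Let $\mathcal O_i(t)$ be the $J_i$-orbit of $t$, and let $\zeta$ be the fraction of slots with $\phi_7(t)=\phi_8(t)$. Put
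\begin{gather*}
Q_j(q)=\frac1n\sum_{\{t,t'\}\in\phi_j}q(h_t)q(h_{t'}),\qquad
\Phi_j(q)=\frac1n\sum_t\E(\alpha_q-h_t)^+-Q_j(q),\\
\pi_i=\frac1n\sum_tp^{|\mathcal O_i(t)|}.
\end{gather*}

\begin{claim}\label{cl:values}
Suppose $M,A,B$ are markers of depths $h$, $\Lambda1_{T_B}$, $\Lambda1_{T_A}$, and each $X_j$ is a $\phi_j$-code.
\begin{enumerate}
\item[(i)] The sum of $X_j$ at exponent $1$ and $M$ at exponent $\alpha_q$ has $\HH\approx1/2+\Phi_j(q)$. This holds with $\lesssim$ if $M$ is replaced by any input silent above $h$.
\item[(ii)] The interference in (T7) has $\HH\gtrsim a_i-\epsilon(\pi_i+2^{-m})$. For exact codes, $\HH\lesssim a_i-\epsilon\pi_i$.
\item[(iii)] The interference in (T8) has $\HH\gtrsim\beta_*+\zeta p^4(1-p)^2-p^6/(1-p^2)$. For exact codes with $\zeta=0$, $\HH\lesssim\beta_*$.
\end{enumerate}
\end{claim}
\begin{IEEEproof}
(i) The level $w_t=(\alpha_q(t)-h_t)^+$ is an integer, and it is positive with probability $q(h_t)$. So the pair $\{t,t'\}$ is entirely hidden with probability $q(h_t)q(h_{t'})$. Apply \eqref{eq:jam}.

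(ii) Apply Lemma~\ref{lem:graph}. The set $N$ contains each slot independently with probability $p$. If $\partial C$ counts the $J_i$-edges with exactly one end in $C$, then
\[
a_i|C|-e(C)=\epsilon|C|-\partial C/2.
\]
Taking $C$ to be the union of the orbits contained in $N$ gives expectation $\epsilon n\pi_i$.

For the upper bound, note that the expression is additive over the connected pieces of $C$. A piece with positive value is either a whole orbit or has more than $m$ slots. A connected set of $m$ slots containing $t$ is traversed by a walk of length $2m-2$ from $t$, so there are at most $7^{2m}$ such sets. One of them lies in $N$ with probability at most $(49p)^m\le2^{-m}$. The expected maximum is therefore at most $\epsilon n(\pi_i+2^{-m})$.

(iii) Apply Lemma~\ref{lem:graph} with $a=1$ and no markers. Say that a link is on at $t$ if its exponent there is $1$. Keep the edges whose link is on at both ends. A connected piece $C$ of this graph has $|C|-e(C)\le1$. Equality holds exactly when $C$ is a path and every link that is on in $C$ belongs to an edge of that path. So the maximum is the number of such closed paths.

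The expected numbers of closed paths with zero, one and two edges are
\[
n(1-p)^2,\qquad np^2(1-p)^2,\qquad (1-\zeta)np^4(1-p)^2.
\]
For each $l\ge3$, there are at most $n$ paths with $l$ edges, and each is closed with probability at most $p^{2l}$.
\end{IEEEproof}

\subsection{Achievability}

Suppose $\TM$ halts, and take the $0$-solution of Proposition~\ref{prop:graph}. We choose independent inputs on its $n$ slots.

Let $X_j$ and $X_j'$ be exact $\phi_j$-codes. Every other user sends $P^{-h'_t/2}$ times a fresh uniform point of $[0,1/2]+\mathrm i[0,1/2]$, which makes it a marker of depth $h'$. For $M$, $M'$ and the followers of $M$, we take $h'=h$. For the corresponding users of $A$ we take $h'=\Lambda1_{T_B}$, and for those of $B$ we take $h'=\Lambda1_{T_A}$. For testers we take $h'=0$.

Random coding over blocks of $n$ slots, with interference treated as noise, achieves the rates \eqref{eq:rate}. A tester has $\HH(S)\approx\Lambda$, so it meets its target if $\HH(S^-)\lesssim\beta$.

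All labels are equally frequent, so $\nm{\Lambda-h}=\Lambda/2$. Equation \eqref{eq:jam} then gives the targets of the senders and of (T1)--(T4). In (T5), let $U\subseteq T_A$ be the set of slots of $T_A$ where $A$ has exponent $0$. Use the cut that is $0$ on $U$, $1$ on $\phi_j(U)$ and $2$ elsewhere. Its norm is $5/4$. Above this cut, each of $X_j,X_j'$ is a function of the symbols sent in $U$, so each contributes at most $1/4$. The cost is thus at most $7/4$.

Finally, a $0$-solution has $\Phi_j=\bar\Phi_j$, $\pi_i\ge\omega_i$ and $\zeta=0$. Claim~\ref{cl:values} gives (T6)--(T8).

For these inputs every error term is $O(\log(\Lambda r)/r)$, with constants that depend only on $K$. This proves (a), with $c$ a fixed multiple of $\lceil\log\Lambda\rceil$.

\subsection{Converse}\label{sec:converse}

Suppose the conclusion of (b) fails. By Fano's inequality, there is a sequence of codes with $P\to\infty$ and $n$ even for which each rate \eqref{eq:rate} is $\gtrsim$ its target. We will construct an $\eta$-solution, which shows that $\TM$ halts.

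The cut $u=\Lambda$ shows that $\HH(S)\lesssim\Lambda$ at every receiver. So the interference at a tester with bound $\beta$ has $\HH\lesssim\beta$.

\begin{claim}\label{cl:markers}
There are labels $h\in V^n$ and halves $T_A,T_B$ such that $M,A,B$ are markers of depths $h$, $\Lambda1_{T_B}$, $\Lambda1_{T_A}$. Each follower is silent above the depth of its marker. Moreover,
\begin{equation}\label{eq:psi2}
\frac1n\sum_t\Psi_2(h_t)\lesssim\av{\Psi_2}.
\end{equation}
\end{claim}
\begin{IEEEproof}
The targets of $M$ and $M'$ give $\HH(M[\Lambda]),\HH(M'[\Lambda])\gtrsim\Lambda/2$. By (T1) and Lemma~\ref{lem:cut}, some $y=\Lambda-u$ satisfies
\[
\nm{\Lambda-y}+\HH(M[y])+\HH(M'[y])+\sum_W\HH(W[y])\lesssim\Lambda/2,
\]
where $W$ runs over the followers of $M$. The first two terms already sum to $\gtrsim\Lambda/2$, so each $\HH(W[y])\approx0$. Apply Lemma~\ref{lem:rigid} with $x=\Lambda$ and $b=0$. It gives a deterministic $h$ with $\nm{y-h}\approx0$ and $\nm{\Lambda-h}\approx\Lambda/2$. Thus $M$ is a marker of depth $h$, and its followers are silent above $h$. In the same way we obtain depths $h^A$ and $h^B$.

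By \eqref{eq:jam}, the rate in (T2) is $\lesssim\nm{(h^B-h^A)^+}$. The two depth vectors have the same mean up to $o(1)$, so this is $\approx\nm{h^A-h^B}/2$. Hence $\nm{h^A-h^B}\approx\Lambda$. After a change of $o(1)$ in norm, the two vectors have the stated form.

By (T3), \eqref{eq:jam} and \eqref{eq:psi}, we have $n^{-1}\sum_t\Psi_i(h_t)\lesssim\av{\Psi_i}$ for $i=1,2$. Since $\av{\Psi_1}=0$, we may round $h$ into $V^n$.
\end{IEEEproof}

\begin{claim}\label{cl:match}
Each $X_j$ is a $\phi_j$-code for a perfect matching $\phi_j$ between $T_A$ and $T_B$.
\end{claim}
\begin{IEEEproof}
Write $X=X_j$ and $X'=X_j'$.

\emph{Step 1: full entropy on each half.} The target of $X$ gives $\HH(X[1])\gtrsim1/2$. By \eqref{eq:jam}, the follower of $A$ in (T4) has rate $\lesssim1/2+\HH(X[T_B])-\HH(X[1])$. So $\HH(X[T_B])\gtrsim1/2$. The same holds for $T_A$, and for $X'$. By \eqref{eq:full},
\begin{equation}\label{eq:half}
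\HH(X[z])\approx\HH(X'[z])\approx\nm z\quad\text{if } z\le1_{T_A}\text{ or }z\le1_{T_B}.
\end{equation}

\emph{Step 2: a random part of one half determines part of the other.} In (T5), let $U$ be the set of slots of $T_A$ where $A$ has exponent $0$. It is a uniformly random subset of $T_A$. The markers have level $0$ on $U$, $2$ on $T_A\setminus U$, and $1$ on $T_B$. By Lemma~\ref{lem:jam}, some cut $u\le2$ at or above this level has cost $\lesssim7/4$.

Put $x=1_{T_B}$, $b=1_U$ and $y=(2-u)1_{T_B}\le x$. On $U$, raising both depths $2-u_t$ to at least $1$ adds at most $2(u_t-1)^+\le u_t$ to the entropy terms. The slots outside $U$ contribute $1+\nm{x-y}$ to $\nm u$. Therefore
\[
1+\nm{x-y}+\HH(X[y+b])+\HH(X'[y+b])\lesssim7/4.
\]
By \eqref{eq:half}, $\HH(X[b])\approx\HH(X'[b])\approx1/4$, and Lemma~\ref{lem:rigid} applies with $\rho=1/4$. It gives $\bar y(U)\le1_{T_B}$ with $\nm{\bar y}\approx1/4$, such that $X[\bar y(U)]$ is determined by $X[U]$. These two variables have the same entropy up to $o(1)$, so each determines the other.

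\emph{Step 3: the map $U\mapsto\bar y(U)$ nearly preserves distance.} The quantity $\HH(Z\mid Z')+\HH(Z'\mid Z)$ satisfies the triangle inequality. By \eqref{eq:half}, its value for $X[z]$ and $X[z']$ is $\approx\nm{z-z'}$ when $z,z'\le1$ are supported on the same half. Let $U,U'$ be uniform subsets of $T_A$, coupled in any way and independent of the inputs. Then Step 2 gives
\begin{equation}\label{eq:iso}
\nm{\bar y(U)-\bar y(U')}\approx\E|U\triangle U'|/n.
\end{equation}
For $U'=T_A\setminus U$, the right side is $1/2=|T_B|/n$. Since the entries of $\bar y$ lie in $[0,1]$, they must on average be within $o(1)$ of $\{0,1\}$. So we may assume that $\bar y(U)$ is the indicator of a set $\kappa(U)\subseteq T_B$.

\emph{Step 4: each slot of $T_B$ follows one slot of $T_A$.} For $t\in T_B$, let $\chi_t(U)=1$ if $t\in\kappa(U)$, and $\chi_t(U)=-1$ otherwise. Let $W_l$ be the Fourier weight of $\chi_t$ at degree $l$, averaged over $t$, so that $\sum_lW_l=1$.

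Equation \eqref{eq:iso} with $U'=T_A\setminus U$ gives $\sum_l(-1)^lW_l\approx-1$, so $W_0\approx0$. Now let $U'$ arise from $U$ by flipping each element independently with probability $1/4$. Then \eqref{eq:iso} gives $\sum_l2^{-l}W_l\approx1/2$. It follows that $W_1\approx1$.

We use the theorem of Friedgut, Kalai and Naor \cite{FKN}. It states that a $\pm1$-valued function on a Boolean cube with degree-one weight at least $1-\delta$ agrees with a coordinate, or its negative, except on a fraction $O(\delta)$ of the cube. So there is a map $s:T_B\to T_A$ with the following property. Except with probability $o(1)$, averaged over $t$, the event $t\in\kappa(U)$ coincides either with $s(t)\in U$ or with $s(t)\notin U$. The choice between the two depends only on $t$.

We exclude the second choice. For sets $U_1,U_2\subseteq T_A$ and any discrete $Z$,
\begin{align}
\HH(Z\mid X[U_1\cap U_2])&\le\HH(Z\mid X[U_1])+\HH(Z\mid X[U_2])+\frac{I(X[U_1];X[U_2]\mid X[U_1\cap U_2])}{n\log P}\notag\\
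&\approx\HH(Z\mid X[U_1])+\HH(Z\mid X[U_2]),\label{eq:cap}
\end{align}
where the last step uses \eqref{eq:half}. Take $U_1,U_2$ independent and uniform. The set $U_3=T_A\setminus(U_1\triangle U_2)$ is uniform and contains $U_1\cap U_2$. By \eqref{eq:cap}, $X[\kappa(U_1)\cap\kappa(U_2)]$ is determined by $X[U_3]$, and hence by $X[\kappa(U_3)]$. By \eqref{eq:half}, the set $(\kappa(U_1)\cap\kappa(U_2))\setminus\kappa(U_3)$ has expected size $o(n)$.

A slot $t$ with the second choice falls in this set when $s(t)\notin U_1\cup U_2$, apart from the errors above. This event has probability $1/4$. So only $o(n)$ slots have the second choice, and $\E|\kappa(U)\triangle s^{-1}(U)|=o(n)$.

Let $L=T_A\setminus s(T_B)$. The uniform sets $U$ and $U\triangle L$ have the same preimage under $s$, so \eqref{eq:iso} gives $|L|=o(n)$. Changing $s$ at $o(n)$ slots makes it a bijection, which defines the matching $\phi$. For uniform $U$ independent of the inputs, $X[U]$ and $X[\phi(U)]$ determine each other.

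\emph{Step 5: arbitrary sets.} Let $D\subseteq T_A$ be any random set, and take $U$ uniform and independent of everything else. The set $U'=T_A\setminus(U\triangle D)$ is also uniform and independent of the inputs, and $U\cap U'=U\cap D$. By \eqref{eq:cap}, $X[\phi(U\cap D)]$ is determined by $X[U\cap D]$. The same holds with $T_A\setminus U$ in place of $U$. So $X[D]$ determines $X[\phi(D)]$. The converse follows because their entropies agree by \eqref{eq:half}.

For a general set $D$ of slots, $X[D]$ and $X[(D\cap T_A)\cup\phi(D\cap T_B)]$ therefore determine each other. The latter has entropy $\approx\E e_\phi(D)/n$.
\end{IEEEproof}

\begin{claim}
For large $P$, the labels $h$ and the matchings $\phi_j$ form an $\eta$-solution.
\end{claim}
\begin{IEEEproof}
The hypotheses of Claim~\ref{cl:values} now hold.

\emph{Condition (S1).} Test (T6) gives $\Phi_j(q_0)\lesssim\bar\Phi_j(q_0)$ and $\Phi_j(q_0\pm f_j)\gtrsim\bar\Phi_j(q_0\pm f_j)$. The quantity $\E(\alpha_q-v)^+=\sum_{l=v}^\nu q(l)$ is linear in $q$, and $Q_j$ is a quadratic form. Taking second differences, we get
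\[
2Q_j(f_j)=2\Phi_j(q_0)-\Phi_j(q_0+f_j)-\Phi_j(q_0-f_j)\lesssim\av{f_j\cdot(f_j\circ\theta_j)}=-\av{f_j^2}.
\]
Together with \eqref{eq:psi2}, this yields
\[
\sum_j\frac1n\sum_{\{t,t'\}\in\phi_j}\big(f_j(h_t)+f_j(h_{t'})\big)^2=\frac1n\sum_t\Psi_2(h_t)+2\sum_jQ_j(f_j)\lesssim0.
\]
A summand vanishes only if $h_{t'}=\theta_j(h_t)$. So (S1) fails at only $o(n)$ slots. As $\Theta$ is connected, every label has frequency $1/\nu+o(1)$.

\emph{Conditions (S2) and (S3).} Test (T7) gives $\pi_i\gtrsim\omega_i-p^{\nu+1}$. An orbit whose edges all respect the labels covers an orbit of $\Theta$. Orbits of size at most $\nu$ that contain any other edge hold only $o(n)$ slots. So, with $o(n)$ exceptions, either $\mathcal O_i(t)$ is faithful and has size $k_i(h_t)$, or it is larger than $k_i(h_t)$.

For $i\le4$, let $\xi$ be the fraction of slots outside faithful orbits. Then $\pi_i\lesssim\omega_i-\xi(1-p)p^\nu$, so $\xi\lesssim p/(1-p)<\eta$. For $i=5$, let $\xi'$ be the fraction of slots in faithful orbits of size $k_0$. Then $\pi_5\lesssim\xi'p^{k_0}+p^{k_0+1}$, so $\xi'\gtrsim k_0/\nu-2p>k_0/\nu-\eta$.

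\emph{Condition (S4).} Test (T8) gives $\zeta\lesssim p^2/((1-p)^2(1-p^2))<\eta$.
\end{IEEEproof}

By Proposition~\ref{prop:graph}, $\TM$ halts. This proves (b) and completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}

For 100 single-antenna users with shadowed Rayleigh fading and no CSIT, the capacity region has no computable constant-gap approximation, and membership in the GDoF region is undecidable. Approximate capacity theorems for fading ICs must therefore restrict the number of users, the topology or the fading. We made no attempt to minimize the number of users, and the cases $3\le K\le99$ are not settled here. Our proof also relies on random link exponents, so it does not decide what happens under plain Rayleigh fading.

\appendices

\section{Proof of Lemma \ref{lem:cut}}\label{app:cut}

A Gaussian-integer variable $W$ has $H(W)\le\log(1+\E|W|^2)+O(1)$. Apply this to $\fl{S(t)}-\fl{\hat S(t)}$ and use Jensen's inequality. We obtain
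\begin{equation}\label{eq:round}
\sum_t\E\big[P^{-u_t}|S(t)-\hat S(t)|^2\big]=O(n)\quad\Longrightarrow\quad H(\fl S\mid\hat S,u)\le n\nm u\log P+O(n).
\end{equation}

\emph{The rate formula.} Condition on the gains. By \eqref{eq:round}, $H(\fl S\mid S+Z)=O(n)$. The fractional part of $S$ is bounded, so $I(S;S+Z\mid\fl S)=O(n)$. Hence $I(S;S+Z)=H(\fl S)+O(n)$. Since the inputs are independent, $I(X_k;Y_k)=I(S;S+Z)-I(S^-;S^-+Z)$. This gives \eqref{eq:rate}.

\emph{The upper bound.} Given a cut $u$, form $\hat S$ by replacing each $X_j(t)$ with its quantized value at depth $\alpha_j(t)-u_t$. Use $0$ if this depth is not positive. Given the inputs and exponents, $S(t)-\hat S(t)$ is Gaussian with variance at most $P^{u_t}\sum_j(2+|X_j(t)|^2)$. So \eqref{eq:round} gives $\HH(S)\lesssim\mathrm{cost}(u)$.

\emph{The lower bound.} Fix the exponents. Let $\tilde X_j$ be independent copies of the inputs, put $\Delta_j=X_j-\tilde X_j$, and form $\tilde S$ with the same $\gamma$. Given the inputs and their copies, the differences $S(t)-\tilde S(t)$ are independent complex Gaussians with variances $\sigma_t^2=\sum_jP^{\alpha_j(t)}|\Delta_j(t)|^2$. Thus $\fl{S(t)}=\fl{\tilde S(t)}$ has probability at most $2/\sigma_t^2$.

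Let $v_t$ be the least nonnegative multiple of $1/r$ such that
\[
|\Delta_j(t)|^2\le P^{v_t-\alpha_j(t)}\quad\text{for all $j$ with }\alpha_j(t)>v_t.
\]
If $v_t>0$, minimality gives $\sigma_t^2>P^{v_t}/4$. So in all cases the probability above is at most $8P^{-v_t}$.

For a fixed vector $u$, put $x_j=(\alpha_j-u)^+$. Let $\mu_{j,u}(z)$ be the probability that $\tilde X_j[x_j]$ differs from $z$ by at most one in every real coordinate. Then $\sum_z\mu_{j,u}(z)\le9^n$. If $v=u$, then each $\tilde X_j[x_j]$ is this close to $X_j[x_j]$. By independence of the copies,
\[
\Pr\big(\fl{\tilde S}=\fl S\mid X_1,\dots,X_K\big)\le8^n\sum_uP^{-\sum_tu_t}\prod_j\mu_{j,u}(X_j[x_j]).
\]
Let the cut $u$ maximize the summand. There are at most $(\Lambda r+1)^n$ summands. Jensen's inequality over $\gamma$ gives
\begin{align*}
H(\fl S\mid\gamma)&=-\E\log\Pr\big(\fl{\tilde S}=\fl S\mid X_1,\dots,X_K,\gamma\big)\\
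&\ge n\nm u\log P-\sum_j\E\log\mu_{j,u}(X_j[x_j])-n\log\big(8(\Lambda r+1)\big).
\end{align*}
By Gibbs' inequality, $-\E\log\mu_{j,u}(X_j[x_j])\ge H(X_j[x_j]\mid u)-n\log9$. Averaging over the exponents completes the proof.

\section{Proof of Proposition \ref{prop:graph}}\label{app:graph}

Let a finitely generated free group act on a finite nonempty set, and let $\mathcal W$ be a finite set of words. The \emph{type} of a point is the set of words in $\mathcal W$ that fix it.

\begin{thm}[\cite{BCLV,BCV}]\label{thm:AL}
An algorithm maps each Turing machine $\TM$ to a finite set of generators, a finite set $\mathcal W$ of words in them, a family $\mathcal A$ of subsets of $\mathcal W$, and a rational $\lambda>0$. If $\TM$ halts, there is a finite action in which every type lies in $\mathcal A$. Otherwise, in every finite action, at least a fraction $\lambda$ of the points have types outside $\mathcal A$.
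\end{thm}

This is \cite[Theorem 1.1]{BCV} composed with the reduction from tailored games to subgroup tests in \cite{BCLV}. To obtain this form, let $\mathcal W$ collect the words of all challenges of the test. Let $\mathcal A$ consist of the types that pass every challenge of positive probability. We may assume $\mathcal A\ne\emptyset$, by adding the identity to $\mathcal W$ and to each allowed type, and then allowing the empty type, which never occurs.

\emph{A system of permutations.} Add generators $x_w$ for $w\in\mathcal W$, $y_\tau$ for $\tau\in\mathcal A$, and $z_{\tau,w}$ for $\tau\in\mathcal A$ and $w\in\mathcal W\setminus\tau$. Impose the relations
\[
x_w^{-1}w=1,\qquad z_{\tau,w}^{-1}x_wy_\tau=1.
\]
Let the list $\Gamma_\tau$ consist of $y_\tau$ and the $x_w$ with $w\in\tau$. Pad it with copies of $y_\tau$ to length $\ell=|\mathcal W|+1$.

Take one pair of indices $(i,i^*)$ for each letter of each relation and for each entry of each list. Take also one spare pair for each generator. The index $i$ stands for the generator and its mate $i^*$ for the inverse, so an inverse letter uses $i^*$. On the set $I$ of all indices, define permutations as follows.
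\begin{itemize}
\item $R_1$ is the identity, and $R_2$ is a single cycle through $I$.
\item $R_3$ exchanges each $i$ with $i^*$.
\item If $i_1,\dots,i_l$ are the unstarred indices of one generator, $R_4$ exchanges $i_k^*$ with $i_{k+1}$, cyclically.
\item For each relation, $R_5$ has a cycle through the indices of its letters in the order in which they act, and a cycle through their mates in the reverse order. On all other pairs it exchanges $i$ with $i^*$.
\item $R_6$ has one cycle through the $\ell$ indices of each list, and one cycle through all other indices. The last cycle is longer than $\ell$.
\item $R_7$ fixes the unstarred spare index of each $z_{\tau,w}$, and has one cycle through all other indices.
\end{itemize}
Let $V=I\times\{0,1\}$. For $j\le7$, let $\theta_j$ join $(i,1)$ to $(R_ji,0)$. Let $\theta_8=\theta_1$. This is a base graph with $k_0=2\ell$.

\emph{Product graphs.} Permutations $\sigma_i$, $i\in I$, of a finite set $\Omega$ define a $\Theta$-graph on $V\times\Omega$, labeled by the first coordinate. Colors $j\le7$ act only on $V$. Color $8$ joins $(i,0,\omega)$ to $(i,1,\sigma_i\omega)$. In this graph (S1) holds exactly and all $J_1$-orbits are faithful. Following the edges shows three further facts.
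\begin{enumerate}
\item Over a cycle $(i_1,\dots,i_l)$ of $R_j$, $j\in\{3,4,5\}$, the faithful $\{j,8\}$-orbits correspond to the fixed points of $\sigma_{i_l}\cdots\sigma_{i_1}$.
\item The faithful $J_5$-orbits of size $k_0$ correspond to pairs $(\tau,\omega)$ such that $\omega$ is fixed by every $\sigma_i$ indexed by the list $\Gamma_\tau$.
\item The pairs joined by both colors $7$ and $8$ correspond to the fixed points of the spare permutations of the $z_{\tau,w}$.
\end{enumerate}

\emph{If $\TM$ halts.} Take an action on $\Omega_0$ with all types in $\mathcal A$, and put $\Omega=\Omega_0\times\mathbb Z_2$. The original generators act on the first coordinate. Let $y_\tau$ flip the second coordinate exactly at the points whose type is not $\tau$. Define $x_w$ and $z_{\tau,w}$ by the relations.

A fixed point of $z_{\tau,w}$ would have type $\tau$ and be fixed by $w\notin\tau$, so none exists. Every point of type $\tau$ is fixed by all of $\Gamma_\tau$. Let each $\sigma_i$ be the permutation for which $i$ stands. By facts 1--3, the product graph is a $0$-solution. Its halves are $I\times\{0\}\times\Omega$ and $I\times\{1\}\times\Omega$.

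\emph{If $\TM$ does not halt.} Suppose an $\eta$-solution exists, with $\eta\le1/2$. The constants in $O(\cdot)$ below are computable from the system.

By (S2), all but $\eta n$ slots lie in faithful $J_1$-orbits, each a copy of $V$. Let $\Omega$ index these copies. By (S1), all but $O(\eta)|\Omega|$ edges of color $8$ join some $(i,0,\omega)$ to some $(i,1,\omega')$. They define partial injections of $\Omega$, which we extend to permutations $\sigma_i$. The resulting product graph differs from the given graph in $O(\eta)|\Omega|$ slots and edges. Faithful orbits have at most $\nu$ slots, so the product graph is an $O(\eta)$-solution.

Let each generator act by its spare permutation. By fact 1 for $R_3$ and $R_4$, every $\sigma_i$ agrees with the permutation for which $i$ stands, except at $O(\eta)|\Omega|$ points. By fact 1 for $R_5$, and by fact 3, all but $O(\eta)|\Omega|$ points satisfy every relation and are moved by every $z_{\tau,w}$. Call these points regular.

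By fact 2, there are at least $(1-O(\eta))|\Omega|$ pairs $(\tau,\omega)$ with $\omega$ regular and fixed by all of $\Gamma_\tau$. In such a pair, $w\omega=x_w\omega=\omega$ for $w\in\tau$. For $w\notin\tau$, we have $w\omega=x_wy_\tau\omega=z_{\tau,w}\omega\ne\omega$. So $\omega$ has type exactly $\tau$, and distinct pairs have distinct points.

Thus only a fraction $O(\eta)$ of the points have types outside $\mathcal A$. The algorithm chooses $\eta$ so that this bound is less than $\lambda$. By Theorem~\ref{thm:AL}, no $\eta$-solution then exists.

\end{document}
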